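\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{specthm}{Theorem}
\renewcommand{\thespecthm}{\Alph{specthm}}
\newtheorem{speccor}[specthm]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}

\DeclareMathOperator{\eig}{eig}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\car}{char}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\At}{\widetilde{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\qform}[1]{\langle #1 \rangle}

\begin{document}

\title[Small eigenspaces for finite simple groups]{Small eigenspaces for finite simple groups:\\ arbitrary characteristic}
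\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20C20 (primary); 20C30, 20C33, 20G05 (secondary)}

\begin{abstract}
For a finite quasisimple group acting irreducibly on a vector space of dimension $d$ over an algebraically closed field, we show that some element has all of its eigenspaces of dimension $O(d \exp(-(\log d)^{1/60}))$. The implied constant is absolute and the characteristic is arbitrary. This confirms a prediction of Guralnick and Malle, who obtained the bound $o(d)$ in characteristic zero. The exponent $1/60$ cannot be replaced by any number larger than $1/2$. The proof makes no use of character values. It rests on generation by conjugates, applied inside the fixed space of a commuting subgroup.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

Let $G$ be a finite group acting irreducibly and nontrivially on a vector space $V$ over an algebraically closed field $k$. In 1966, P.~Neumann conjectured that some element of $G$ has a fixed space of dimension at most $\frac13 \dim V$. After partial results, among them \cite{SS} and \cite{GMar}, this was proved by Guralnick and Malle \cite{GM}. (The companion conjecture for permutation groups was settled recently in \cite{GGL}.) The constant $\frac13$ is attained in dimension 3, and one would like to know what happens when $\dim V$ is large.

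For arbitrary groups, large dimension does not force small eigenspaces. A direct power of $A_5$ has exponent 30, so each of its elements has an eigenspace of dimension at least $\frac1{30}\dim V$. For \emph{simple} groups, Guralnick and Malle predicted that $\frac13$ can be replaced by any $\epsilon > 0$ once $\dim V$ is large enough, and they proved this for $\car k = 0$ \cite[\S6]{GM}. To our knowledge the case of positive characteristic has remained open, the best general bound being a fixed fraction of $\dim V$. We settle it, with a rate.

\begin{specthm} \label{MT}
There is an absolute constant $C$ with the following property. Let $G$ be a finite quasisimple group, $k$ an algebraically closed field, and $V$ an irreducible $kG$-module of dimension $d$. Then there is a $g \in G$ such that every eigenspace of $g$ on $V$ has dimension at most
\[
C\, d \exp\bigl(-(\log d)^{1/60}\bigr).
\]
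\end{specthm}

Apart from the value of the exponent, this is best possible: the statement is false for every exponent larger than $1/2$, see Example \ref{sharp}. Table \ref{bounds} lists what we prove for the individual families. For groups of Lie type in cross characteristic, it gives the optimal order $\exp(-c\sqrt{\log d})$ for the ratio.

\begin{table}[ht]
\begin{tabular}{cc|c|c}
$G$ & $\car k$ & bound & Reference \\ \hline
alternating of degree $n$ & any & $n^{-1/3}$ & Cor.~\ref{cuberoot} \\
alternating & any & $\exp(-c(\log d)^{1/24})$ & Prop.~\ref{alt} \\
Lie type of rank $\ell$ & any & $\ell^{-1/3}$ & Cor.~\ref{rank} \\
Lie type of rank $\ell$ & $\ne p$ & $q^{-c\ell}$ & Prop.~\ref{cross} \\
Lie type & $= p$ & $\exp(-c(\log d)^{1/50})$ & Prop.~\ref{defining}
\end{tabular}
\caption{Bounds, up to an absolute factor, for the proportion of a nontrivial irreducible module occupied by the largest eigenspace of a suitable element. The parameters $p$ and $q$ are defined in \S\ref{classical.sec}.} \label{bounds}
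\end{table}

The prediction of Guralnick and Malle is an immediate consequence.

\begin{speccor} \label{GMconj}
For each $\epsilon > 0$ there is an $N$ such that, if $G$ is a finite quasisimple group and $V$ is an absolutely irreducible $G$-module of dimension at least $N$ over any field, then some $g \in G$ has no eigenspace of dimension greater than $\epsilon \dim V$.
\end{speccor}

We also obtain a statement about algebraic groups that is uniform in the rank and the characteristic.

\begin{speccor} \label{weights}
In an irreducible representation of dimension $d$ of a simple algebraic group over an algebraically closed field, every weight has multiplicity at most $C d \exp(-(\log d)^{1/60})$.
\end{speccor}

These are proved in Section \ref{proof.sec}. Theorem \ref{MT} depends on the classification of finite simple groups.

\subsection*{Remarks on the proof}
In characteristic zero, eigenspaces are controlled by character values, for which there are strong estimates such as \cite{LaSh} and \cite{LT}. Much less is known about Brauer characters. The estimates in \cite{BLST}, for instance, concern certain elements of groups of Lie type in cross characteristic and involve constants that depend on the rank.

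We start instead from the device used by Garibaldi and Guralnick to prove generic freeness \cite[Lemma 1.1]{GG}: if $e$ conjugates of $x$ have no common fixed vector, then $\dim V^x \le (1-1/e)\dim V$, whatever $V$ may be. (For finite groups, compare \cite{HLS} and \cite{GS}.) As $e \ge 2$, this alone never gives a proportion below $\frac12$. We get past that barrier by applying it to a subspace of $V$. Suppose that $x$ and $y$ commute and that $V^x$ and $V^y$ nearly coincide. This common space is then nearly fixed by each conjugate of $x$ under the centralizer of $y$, and vice versa. If boundedly many such conjugates generate $G$, then $V^x$ is nearly zero.

This idea handles alternating groups and groups of large rank (Sections \ref{prime.sec} and \ref{classical.sec}). Section \ref{decay.sec} improves the resulting polynomial saving by an exchangeability argument in the spirit of the theorems of de Finetti and Thoma \cite{Thoma}. Two older ideas complete the proof. One is to let a torus permute the characters of a unipotent subgroup, as in \cite{LanS}. The other is to use a basis of essential monomials in the sense of Vinberg, see \cite{FFL}.

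\subsection*{Notation}
Throughout, $k$ is algebraically closed and modules are finite-dimensional over $k$. We write $V^H$ for the fixed space of a group or an element $H$, and $\eig(g,V)$ for the largest dimension of an eigenspace of $g$ on $V$. For $V \ne 0$, put
\[
\eps(g,V) := \eig(g,V)/\dim V \quad \text{and} \quad \eps(G,V) := \min_{g \in G} \eps(g,V).
\]
The letters $C$ and $c$ denote positive absolute constants that may change from line to line. Constants with a subscript are fixed. ``Large'' means larger than a suitable absolute constant.

For $n \ge 5$, let $\At_n$ be the nonsplit double cover of $A_n$. We regard $A_n$-modules as $\At_n$-modules. For $S \subseteq \{1, \ldots, n\}$ with $|S| \ge 5$, the preimage $\At(S)$ of $\Alt(S)$ is a copy of $\At_{|S|}$. It is perfect, so no proper subgroup of it maps onto $\Alt(S)$. We identify an element or subgroup of $A_n$ of odd order with its unique lift of odd order. For an $\At_n$-module $V$ and $5 \le m \le n$, set
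\[
h_V(m) := \dim V^{\At(S)} \quad \text{where $|S| = m$.}
\]

\section{Key inequalities} \label{key.sec}

\subsection*{Inequalities}
Here is the inequality from \cite{GG} in the relative form that we need.

\begin{lem} \label{key}
Let $V$ be a module for a group, let $H$ be the subgroup generated by subgroups $H_1, \ldots, H_e$, and let $U$ be a subspace of $V$. Then
\[
\codim_U (U \cap V^H) \le \sum\nolimits_i \codim_U (U \cap V^{H_i}).
\]
If $U \subseteq U'$ and $H_i$ is conjugate to a subgroup $K$ by an element stabilizing $U'$, then the $i$-th term is at most $\codim_{U'}(U' \cap V^K)$.
\end{lem}

\begin{proof}
Codimension is subadditive on intersections. For the second claim, $U/(U \cap V^{H_i})$ embeds in $U'/(U' \cap V^{H_i})$, which is isomorphic to $U'/(U' \cap V^K)$.
\end{proof}

\begin{lem} \label{easy}
Let $g$ act invertibly on nonzero spaces $V$ and $W$.
\begin{enumerate}
\item \label{orbits} If $V = V_0 \oplus \bigoplus_{i \in I} V_i$, where $g$ stabilizes $V_0$ and permutes the other summands in orbits of length at least $m$, then $\eig(g,V) \le \dim V_0 + \frac1m \dim V$.
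\item \label{tensor} $\eps(g, V \otimes W) \le \eps(g,V)$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{orbits}, an eigenvector with a given eigenvalue is determined by its components in $V_0$ and in one summand from each orbit. For \eqref{tensor}, a complete $g$-stable flag in $W$ filters $V \otimes W$ by copies of $V$, and on each of them $g$ acts by a nonzero multiple of its action on $V$.
\end{proof}

\subsection*{Generation}
We use two published results on conjugates in a nonabelian finite simple group $\Gamma$.
\begin{enumerate}
\item[(G1)] There is an absolute constant $c_0$ such that every nontrivial conjugacy class $K$ satisfies $K^j = \Gamma$ for all $j \ge c_0 \log|\Gamma|/\log|K|$ \cite[Th.~1.1]{LS}.
\item[(G2)] If $\Gamma$ is classical with natural module of dimension $D \ge 5$, then each nontrivial element has $D+1$ conjugates that generate $\Gamma$ \cite[Th.~4.2]{GS}.
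\end{enumerate}

\subsection*{An example}

\begin{eg} \label{sharp}
If $g$ has order $o$, then $V$ is generated by $\eig(g,V)$ elements as a module over $k[t]/(t^o-1)$, so $\eps(g,V) \ge 1/o$. Elements of $G = \SL_n(2)$ have order less than $2^n$. The Steinberg module $V$, in characteristic 0 or 2, is irreducible of dimension $d = 2^{n(n-1)/2}$. Hence $\eps(G,V) \ge \exp(-C\sqrt{\log d})$, and \emph{the exponent in Theorem \ref{MT} cannot exceed $1/2$.}
\end{eg}

\section{Permutations of prime order} \label{prime.sec}

The modules in this section and the next need not be irreducible or semisimple.

\begin{lem} \label{convex}
For an $\At_n$-module $V$ and $5 < m \le m' \le n$, we have
\[
0 \le h_V(m) - h_V(m') \le \frac{m'-m}{m-5} \dim V.
\]
\end{lem}

\begin{proof}
Let $6 \le j < n$, and let $S$, $T$ be $j$-sets meeting in $j-1$ points. The fixed spaces of $\At(S)$ and $\At(T)$ lie in that of $\At(S \cap T)$ and intersect in that of $\At(S \cup T)$. Thus $2h_V(j) \le h_V(j-1) + h_V(j+1)$. So the nonnegative differences $h_V(j) - h_V(j+1)$ are nonincreasing for $j \ge 5$. Their sum is at most $\dim V$, hence those with $j \ge m$ are at most $\dim V/(m-5)$.
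\end{proof}

The next lemma is the heart of the paper.

\begin{lem} \label{free}
Let $r \ge 5$ be a prime different from $\car k$, and let $m = r^2 y$ for an integer $y \ge 3$. If $g \in A_m$ has order $r$ and no fixed points, then
\[
\eig(g,V) \le h_V(m) + C \dim V / r
\]
for every $\At_m$-module $V$.
\end{lem}

\begin{proof}
Identify the $m$ points with $\Omega := \F_r \times \F_r \times Y$, where $|Y| = y$. Let $g_1$ and $g_2$ add 1 to the first and second coordinate respectively. Both are conjugate to $g$ in $A_m$. Put $E := \qform{g_1, g_2}$.

The perfect group $\SL_2(r)$ acts on $\Omega$ by even permutations, normalizes $E$, and is transitive on the nontrivial characters of $E$. These characters therefore occur in $V$ with a common multiplicity, which is at most $\dim V/(r^2-1)$. It follows that the eigenspaces of $g_1$ other than $V^{g_1}$ have dimension at most $2\dim V/r$, and that
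\begin{equation} \label{close}
\dim V^{g_i} - \dim V^E \le \dim V / r \quad \text{for $i = 1, 2$.}
\end{equation}

Let $H_i \cong A_{ry}$ be the alternating group of $\F_r \times Y$, acting on $\Omega$ through the $i$-th and third coordinates. Then $H_1$ contains $g_1$ and centralizes $g_2$, and symmetrically for $H_2$. The class of $g_i$ in $H_i$ has size $(ry)!/(r^y y!) \ge |H_i|^{1/2}$. Since $H_i$ is 2-generated, (G1) provides an absolute constant $e$ such that $H_i$ is generated by $e$ of the $H_i$-conjugates of $g_i$.

We claim that $H_1$ and $H_2$ generate $A_m$. Take points $\omega = (i,j,u)$, $\omega' = (i',j,u')$ and $\omega'' = (i,j',u'')$ with $u, u', u''$ distinct. Let $\sigma \in H_1$ be induced by a 3-cycle that sends $(i,u)$ to $(i',u')$ and whose third point lies in $\F_r \times \{u'\}$. Define $\tau \in H_2$ in the same way from $(j,u)$ and $(j',u'')$. The supports of $\sigma$ and $\tau$ in $\Omega$ meet only in $\omega$, so $\sigma\tau\sigma^{-1}\tau^{-1}$ is a 3-cycle on $\{\omega, \omega', \omega''\}$. As $y \ge 3$, these triples connect $\Omega$, so the corresponding 3-cycles generate $A_m$.

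Our $2e$ conjugates therefore generate $\At_m$. The preimage of $H_1$ stabilizes $V^{g_2}$ and the preimage of $H_2$ stabilizes $V^{g_1}$. Apply Lemma \ref{key} with $U = V^E$ and with $U' = V^{g_2}$ or $V^{g_1}$. By \eqref{close}, it gives $\dim V^E - h_V(m) \le 2e\dim V/r$. A second use of \eqref{close} bounds $\dim V^{g_1}$ as required.
\end{proof}

\begin{prop} \label{prime}
There is an absolute constant $C_0$ such that, for each prime $r \ge 5$ different from $\car k$ and each $b \ge r^3$, some $g \in A_b$ of order $r$ satisfies
\[
\eig(g,V) \le h_V(b) + C_0 \dim V/r
\]
for all $\At_b$-modules $V$.
\end{prop}

\begin{proof}
Use Lemma \ref{free} with $m = r^2\lfloor b/r^2 \rfloor \ge r^3$. By Lemma \ref{convex}, $h_V(m) - h_V(b) \le 2 \dim V/r$.
\end{proof}

For large $n$ there are at least two primes between $\frac14 n^{1/3}$ and $n^{1/3}$, so we find:

\begin{cor} \label{cuberoot}
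Every nonzero $\At_n$-module $V$ has $\eps(\At_n, V) \le h_V(n)/\dim V + Cn^{-1/3}$. \qed
\end{cor}

Several primes can be used at once.

\begin{cor} \label{many}
If $n$ is large and $t$ is an integer with $1 \le t \le n^{1/10}$, then every nonzero $\At_n$-module $V$ has
\[
\eps(\At_n, V) \le 2^{-t} + 2 h_V(\lfloor n/t \rfloor)/\dim V.
\]
\end{cor}

\begin{proof}
Choose disjoint sets $B_1, \ldots, B_t$ of size $b := \lfloor n/t \rfloor$. Choose distinct primes $r_1, \ldots, r_t$, different from $\car k$, between $\max\{5, 2C_0\}$ and $n^{1/4}$. Let $g_i \in \At(B_i)$ be the element of order $r_i$ from Proposition \ref{prime}, and put $g := g_1 \cdots g_t$.

Each $g_i$ is a power of $g$, so an eigenspace of $g$ has the form $U_t$, where $U_j := \bigcap_{i \le j} \ker(g_i - \zeta_i)$ for some $\zeta_i \in k$ and $U_0 := V$. As $U_{j-1}$ is an $\At(B_j)$-submodule of $V$, the proposition gives $\dim U_j \le h_V(b) + \frac12 \dim U_{j-1}$. Now iterate.
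\end{proof}

\section{Interlude: decay of invariants} \label{decay.sec}

To exploit Corollary \ref{many}, we need $h_V(m)$ to decay exponentially in $m$. Lemma \ref{free} lets us replace the fixed space of an alternating group by that of an abelian group, for which the Cauchy--Schwarz inequality is available.

\begin{lem} \label{logconvex}
There is an absolute constant $C_1$ such that the following holds. Let $W$ be a nonzero $\At_N$-module and let $N^{-1/5} \le x \le \frac12$. If $m, m' \in [5,N]$ are integers within distance $2$ of $xN$ and $(2x-x^2)N$ respectively, then
\[
\frac{h_W(m')}{\dim W} \ge \left( \frac{h_W(m)}{\dim W} \right)^2 - C_1 N^{-1/5}.
\]
\end{lem}

\begin{proof}
We may assume that $N$ is large. Pick a prime $r \ne \car k$ between $N^{1/5}$ and $4N^{1/5}$, and put $b := 3r^2$ and $t := \lfloor N/b \rfloor$. Let $g_1, \ldots, g_t$ be permutations of order $r$ with disjoint supports of size $b$. For $J \subseteq \{1, \ldots, t\}$, let $W_J$ be the common fixed space of the $g_i$ with $i \in J$. If $J \ne \emptyset$, then $W_J$ contains the fixed space of $\At(S)$, where $S$ is the union of the supports, and is contained in the fixed space of $\prod_{i \in J} g_i$. So Lemma \ref{free} gives
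\begin{equation} \label{sandwich}
0 \le \dim W_J - h_W(b|J|) \le C \dim W/r.
\end{equation}

Write $W = \bigoplus_\psi W_\psi$, where $\psi$ runs over the characters of $\qform{g_1, \ldots, g_t}$, and let $|\psi|$ be the number of $i$ with $\psi(g_i) \ne 1$. Choose $J$ at random by including each $i$ independently with probability $z$. The expected value of $\dim W_J/\dim W$ is
\[
P(z) := \sum\nolimits_\psi \frac{\dim W_\psi}{\dim W} (1-z)^{|\psi|}.
\]
Since $1 - (2x - x^2) = (1-x)^2$, the Cauchy--Schwarz inequality gives $P(2x-x^2) \ge P(x)^2$.

It remains to show that $|P(z) - h_W(j)/\dim W| \le CN^{-1/5}$ whenever $N^{-1/5} \le z \le \frac34$ and $|j - zN| \le 2$. For every $J$ we have
\[
\frac{|\dim W_J - h_W(j)|}{\dim W} \le \frac{C}{r} + \frac{3 \bigl| b|J| - j \bigr|}{zN}.
\]
Indeed, this follows from \eqref{sandwich} and Lemma \ref{convex} if $b|J| \ge zN/2$, and otherwise the right side is at least 1. The mean of $b|J|$ is within $b$ of $zN$ and its variance is at most $zNb$. As $b/(zN) \le CN^{-2/5}$, the expected value of the right side is at most $CN^{-1/5}$.
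\end{proof}

\begin{prop} \label{decay}
Suppose that $s$ is large, $s \le n-5$, and $V$ is an $\At_n$-module with $h_V(n-s) = 0$. Then, for $5 \le m \le n$,
\[
h_V(m) \le (3/4)^{\lfloor s^{1/6} m/(2n) \rfloor} \dim V.
\]
\end{prop}

\begin{proof}
Put $x := s^{-1/6}$, $N_0 := n$, and $N_{i+1} := N_i - \lceil xN_i \rceil$, stopping at the first index $I$ with $N_I \le s$. Let $S_i := \{1, \ldots, n - N_i\}$ and $B_i := S_{i+1} \setminus S_i$; note that $|B_i| \ge s^{5/6} \ge 5$. Put $V_0 := V$, $V_i := V^{\At(S_i)}$ for $i \ge 1$, and $d_i := \dim V_i$. By hypothesis $d_I = 0$. When $d_i \ne 0$, set $\theta_i := d_{i+1}/d_i$.

We claim that
\begin{equation} \label{step}
\theta_{i+1} \ge \theta_i - 2C_1 N_i^{-1/5} \quad \text{if $i \le I-2$, $d_i \ne 0$ and $\theta_i \ge \tfrac12$.}
\end{equation}
View $W := V_i$ as a module for the copy of $\At_{N_i}$ on the complement of $S_i$. The space $W^{\At(B_i)}$ contains $V_{i+1}$, so its dimension is $\beta d_i$ for some $\beta \ge \theta_i$. It also contains $W^{\At(B_i \cup B_{i+1})}$, whose dimension is at least $(\beta^2 - C_1 N_i^{-1/5}) d_i$ by Lemma \ref{logconvex}. These two subspaces intersect in $V_{i+2}$, because the sets $S_{i+1}$ and $B_i \cup B_{i+1}$ overlap and have union $S_{i+2}$. Therefore
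\[
\theta_i \theta_{i+1} = d_{i+2}/d_i \ge \theta_i + \beta^2 - \beta - C_1 N_i^{-1/5} \ge \theta_i^2 - C_1 N_i^{-1/5},
\]
where we used that $\beta^2 - \beta$ is increasing for $\beta \ge \frac12$. This proves \eqref{step}.

The errors in \eqref{step} add up to at most
\[
2C_1 s^{-1/5} \sum\nolimits_{j \ge 0} (1-x)^{j/5} \le 10\, C_1 s^{-1/30} \le \tfrac14.
\]
Hence, if $\theta_i \ge \frac34$ for some $i < I$, then $\theta_j \ge \frac12$ for $i \le j < I$, which contradicts $d_I = 0$. We conclude that $d_i \le (3/4)^i \dim V$ for all $i \le I$.

Finally, $|S_i| \le 2xni$. So $h_V(m) \le d_i$ for $i = \min\{I, \lfloor m/(2xn) \rfloor\}$, and the proposition follows.
\end{proof}

\section{Alternating groups}

\begin{prop} \label{alt}
If $V$ is an irreducible $\At_n$-module of dimension $d$, then $\eps(\At_n, V) \le C\exp(-c(\log d)^{1/24})$.
\end{prop}

\begin{proof}
We may assume that $L := \log d$ is large, so $n$ is large and $h_V(n) = 0$. If $\log n \ge \sqrt{L}$, then Corollary \ref{cuberoot} suffices.

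Otherwise, let $s$ be the largest integer with $n^s < d$. Then $s \ge \sqrt{L} - 1$, and $s < n/2$ because $d^2 \le n!$. The orbit of a nonzero vector fixed by $\At_{n-s}$ would span $V$ and have at most $n^s$ elements, so $h_V(n-s) = 0$. For $t := \lfloor s^{1/12} \rfloor$, Proposition \ref{decay} gives $h_V(\lfloor n/t \rfloor) \le Cd\exp(-cs^{1/12})$. Now apply Corollary \ref{many}.
\end{proof}

\section{Groups of large rank} \label{classical.sec}

\subsection*{Groups of Lie type}
In this section and the next two, $G = \bG^F$ is a quasisimple group of Lie type. Here $\bG$ is simple and simply connected of rank $\ell$ in characteristic $p$, and $F$ is a Steinberg endomorphism. We omit type $B_\ell$ with $p = 2$, since it gives the same finite groups as type $C_\ell$. Fix an $F$-stable maximal torus $T$ in an $F$-stable Borel subgroup. Let $\Phi^+$ be the set of positive roots, put $a := |\Phi^+| \le 2\ell^2$, and let $2\rho^\vee$ be the sum of the positive coroots.

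For characters $\mu$ of $T$ we have $\mu \circ F = q\sigma(\mu)$, where $q = p^f$ with $f \ge 1$ and one of the following holds.
\begin{itemize}
\item $\sigma$ is a diagram automorphism of order $\delta \le 3$. We put $Q := q^\delta$.
\item $G$ is a Suzuki or Ree group, $\sigma^2 = p$, and $\sigma$ sends each positive root to $1$ or $p$ times a positive root. We put $\delta := 2$ and $Q := pq^2$.
\end{itemize}
In both cases $F^\delta$ is the $Q$-th power map on $T$. Let $\zeta$ generate $\F_Q^\times$. For a cocharacter $\gamma$ of $T$, the element $g_\gamma := \prod_{i=0}^{\delta-1} F^i(\gamma(\zeta))$ belongs to $G$, and
\begin{equation} \label{value}
\mu(g_\gamma) = \zeta^{e(\mu)} \quad \text{where} \quad e(\mu) := \sum\nolimits_{i=0}^{\delta-1} q^i \qform{\sigma^i \mu, \gamma}.
\end{equation}

\subsection*{Two subgroups}
Suppose that $\ell \ge 100$, so $G$ is classical. Then $G$ has a subgroup $S \cong \SL_n(q')$ with $q' \in \{q, q^2\}$ and $n \ge \ell/2$. Namely, $S = G$ in the linear case. In the other cases $n$ is the Witt index, and $S$ is the derived group of the standard Levi subgroup that stabilizes two maximal totally singular subspaces with dual bases $e_1, \ldots, e_n$ and $f_1, \ldots, f_n$. The even permutation matrices form a subgroup $A_n$ of $S$, which normalizes $T$.

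In the linear case, let $X$ be the subgroup $\SL_5(q)$ on the last five coordinates. Otherwise, let $X$ be the subgroup generated by the root subgroups that act trivially on $e_i$ and $f_i$ for all $i \le n-5$. Thus $X$ is a quasisimple classical group whose natural module has dimension between 5 and 12. It centralizes the subgroup $\SL_{n-5}(q')$ of $S$ on the first $n-5$ coordinates, and it contains a 3-cycle of $A_n$. The root subgroups of $G$ for the simple roots and their negatives are all $A_n$-conjugate to subgroups of $X$, so $G = \qform{A_n, X}$.

\begin{lem} \label{absorb}
Suppose $\ell \ge 100$. If $V$ is a $kG$-module with $V^G = 0$ and $U$ is an $X$-stable subspace, then $\dim U \le 14 \codim_U(U \cap V^{A_n})$.
\end{lem}

\begin{proof}
By (G2), $X$ is generated by 13 of the $X$-conjugates of a 3-cycle of $A_n$. Together with $A_n$ these generate $G$. Apply Lemma \ref{key} with $U' = U$.
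\end{proof}

\begin{cor} \label{rank}
For every nontrivial irreducible $kG$-module $V$, we have $\eps(G,V) \le C\ell^{-1/3}$.
\end{cor}

\begin{proof}
We may assume that $\ell \ge 100$. Take $U = V^{A_{n-5}}$ in Lemma \ref{absorb}. By Lemma \ref{convex}, $h_V(n) \le \dim U \le 70 \dim V/(n-10)$. Now use Corollary \ref{cuberoot}.
\end{proof}

\section{Lie type and $\car k \ne p$}

\begin{prop} \label{cross}
Suppose $\car k \ne p$. If $V$ is a nontrivial irreducible $kG$-module of dimension $d$, then $\eps(G,V) \le Cq^{-c\ell}$. In particular, $\eps(G,V) \le C\exp(-c\sqrt{\log d})$.
\end{prop}

\begin{proof}
The second claim follows from the first, since $\log d \le \log|G| \le C\ell^2 \log q$.

\subsubsection*{Case $\ell \ge 100$}
Divide $\{1, \ldots, n\}$ into consecutive intervals $I_1, I_2, I_3$ with $|I_1| = |I_2| = m := \lfloor n/3 \rfloor$. For $i \ne j$, let $E_{ij} \le S$ consist of the matrices that differ from the identity only in the block $I_i \times I_j$.

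Let $\{i,j,l\} = \{1,2,3\}$. A character of the elementary abelian $p$-group $E_{ij}E_{il}$ is given by $|I_i|$ vectors in $\F_{q'}^{I_j \cup I_l}$, and it is trivial on $E_{ij}$ exactly when all these vectors vanish on $I_j$. The special linear group on $I_j \cup I_l$ normalizes $E_{ij}E_{il}$ and is transitive on nonzero vectors. So in each of its orbits on nontrivial characters, the proportion that are trivial on $E_{ij}$ is at most $q^{-m}$. Multiplicities in $V$ are constant on orbits, hence $V^{E_{ij}} \cap V^{E_{il}}$ has codimension at most $q^{-m}d$ in $V^{E_{ij}}$. The same argument applies with $E_{lj}$ in place of $E_{il}$.

These estimates cover each pair of consecutive terms of the sequence
\[
E_{12},\ E_{13},\ E_{23},\ E_{21},\ E_{31},\ E_{32},
\]
and the six groups generate $S$. Intersecting their fixed spaces in order, we see that $V^S$ has codimension at most $5q^{-m}d$ in $U := V^{E_{12}}$. Since $X$ centralizes $E_{12}$, Lemma \ref{absorb} gives $\dim U \le 70 q^{-m} d$.

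Let $g$ generate a Singer subgroup of the group $\SL_m(q')$ on $I_1$. It has order at least $q^{m-1}$, and $\qform{g}$ acts freely on the nontrivial characters of $E_{12}$. By Lemma \ref{easy}\eqref{orbits}, $\eps(g,V) \le 70q^{-m} + q^{1-m} \le Cq^{-\ell/8}$.

\subsubsection*{Case $\ell < 100$}
Let $P$ be the Sylow $p$-subgroup of $G$ in our Borel subgroup, and let $\pi \in kP$ be the averaging idempotent. If $V^P \ne 0$, pick a $T^F$-eigenvector $v \in V^P$. Then $V^P = \pi \, kG\, v$. By the Bruhat decomposition, this is spanned by the vectors $\pi \dot{w} v$ for $w$ in the Weyl group of $G$. So $\dim V^P \le C$.

Take $g := g_\gamma$ with $\gamma = 2\rho^\vee$. For $\alpha \in \Phi^+$ we have $0 < e(\alpha) \le Cq^{\delta-1}$ in \eqref{value}. The least order $m$ of the roots of unity $\alpha(g)$ therefore satisfies $m \ge cq$. For $0 < j < m$, the element $g^j$ centralizes no nonidentity element of $P$. Such an automorphism fixes no nontrivial conjugacy class and hence, by Brauer's permutation lemma, no nontrivial irreducible $kP$-module. So $g$ permutes the nontrivial $P$-isotypic components of $V$ in orbits of length at least $m$. As $V \ne V^P$, this shows that $d \ge m$. Lemma \ref{easy}\eqref{orbits} now gives $\eps(g,V) \le C/d + 1/m \le C/q$.
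\end{proof}

\section{Lie type and $\car k = p$}

In this section $\car k = p$, and $L(\la)$ is the irreducible $\bG$-module with highest weight $\la$. We use two standard facts.
\begin{itemize}
\item Every irreducible $kG$-module is the restriction of a product of Frobenius twists $\bigotimes_{i \in I} L(\la_i)^{[i]}$, where $I \subseteq \{0, \ldots, f\}$ and each $\la_i$ is nonzero and $p$-restricted. See \cite[Th.~13.3]{St} and \cite[II.3.17]{J}.
\item If $\la$ is $p$-restricted, then $L(\la)$ is irreducible for the Lie algebra of $\bG$ \cite[II.3.15]{J}.
\end{itemize}

\subsection*{Monomial bases}
Fix a nonzero $p$-restricted weight $\la$. Put $V := L(\la)$, $d := \dim V$, and $H := \qform{\la, 2\rho^\vee}$, so $1 \le H \le (p-1)a^2$. For a cocharacter $\gamma$, a \emph{$\gamma$-level} of $V$ is the sum of the weight spaces $V_\mu$ with a given value of $\qform{\mu,\gamma}$.

Let $v$ be a highest weight vector and let $y_\alpha$ be a root vector for $-\alpha$. Then $V$ is spanned by the vectors $y^{\bm} v$, where $y^{\bm} = \prod_{\alpha \in \Phi^+} y_\alpha^{m_\alpha}$ is an ordered monomial. Order the exponents $\bm$ by total degree and then lexicographically. Let $D$ be the set of $\bm$ such that $y^{\bm}v$ is not in the span of the earlier vectors. Then $D$ indexes a basis of $V$, and we say that $\bm$ has weight $\la - \sum m_\alpha \alpha$. Each $\bm \in D$ has $m_\alpha \le H$ for all $\alpha$.

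The $y_\alpha$ commute modulo terms of lower degree. So if $y^{\bm}v$ is a combination of earlier vectors, the same holds after raising any entry of $\bm$. In other words, \emph{$D$ is closed under lowering entries.}

\begin{lem} \label{levels}
With this notation:
\begin{enumerate}
\item \label{half} If the integers $\qform{\alpha,\gamma}$ for $\alpha \in \Phi^+$ are positive and distinct, then each $\gamma$-level has dimension at most $d/2$.
\item \label{tall} Each $2\rho^\vee$-level has dimension at most $2a^3 d/H$.
\item \label{mult} If $\bG$ is classical, then $\dim V_\mu \le 2^{-j} d + (aH+1)^{32j^2}$ for all weights $\mu$ and integers $j \ge 1$.
\end{enumerate}
\end{lem}

\begin{proof}
For \eqref{half}, the level containing $v$ has dimension $1 \le d/2$. In any other level, lower one nonzero entry $m_\alpha$ of each $\bm \in D$ by 1. The result lies in a different level, which determines $\alpha$. So this is an injection from the basis of the level to its complement in $D$.

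For \eqref{tall}, the longest element of the Weyl group lets us assume that $\qform{\mu, 2\rho^\vee} \le 0$ on the level. Each $\bm$ in the level then has $\sum 2m_\alpha \hgt(\alpha) \ge H$, so we can select an $\alpha$ with $m_\alpha \ge H/(2a^2)$. Lowering that entry produces at least $H/(2a^2)$ elements of $D$. An element of $D$ is produced at most $a$ times, because $\bm$ can be recovered from it once $\alpha$ is known.

For \eqref{mult}, write the roots in the usual coordinates, in which each has at most two nonzero entries. Call a set of positive roots \emph{coherent} if no two of its members have entries of opposite sign in the same coordinate. Assigning a random sign to each coordinate shows that any $32j^2$ positive roots include a coherent set of $8j^2$. The members of a coherent $j$-set are supported on the support of their sum, which has at most $2j$ coordinates and so carries at most $4j^2$ positive roots. Hence at most $\binom{4j^2}{j}$ coherent $j$-sets have a given sum.

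Let $M$ be the number of $\bm \in D$ of weight $\mu$ with at least $32j^2$ nonzero entries. For each such $\bm$ and each coherent $j$-set $\Sigma$ in its support, lower the entries indexed by $\Sigma$ by 1. The result lies in $D$, and its weight determines the sum of $\Sigma$. Therefore $M \binom{8j^2}{j} \le \binom{4j^2}{j} d$, whence $M \le 2^{-j}d$. At most $(aH+1)^{32j^2}$ elements of $D$ have fewer than $32j^2$ nonzero entries.
\end{proof}

\subsection*{Restricted modules}

\begin{prop} \label{restricted}
For $V = L(\la)$ as above, $\eps(G,V) \le C\exp(-c(\log d)^{1/25})$.
\end{prop}

\begin{proof}
We may assume that $L := \log d$ is large. This excludes the Suzuki and Ree groups, for which $d$ is bounded. By Corollary \ref{rank} we may also assume that $\log \ell \le L^{1/20}$.

Let $g \in G$ be the image under $2\rho^\vee$ of a generator of $\F_q^\times$. An eigenspace of $g$ is a sum of at most $2H/(q-1) + 1 \le 3a^2$ levels, so $\eps(g,V) \le 6a^5/H$ by Lemma \ref{levels}\eqref{tall}. This is enough if $\log H \ge L^{1/10}$, so suppose that $\log H < L^{1/10}$.

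From $d \le (H+1)^a$ we now get $\ell \ge cL^{9/20}$. So $\bG$ is classical, and $G$ contains the subgroup $A_n$ of \S\ref{classical.sec}. Lemma \ref{levels}\eqref{mult} with $j = \lfloor L^{1/3} \rfloor$ gives
\begin{equation} \label{smallmult}
\dim V_\mu \le d \exp(-cL^{1/3}) \quad \text{for all $\mu$.}
\end{equation}
Put $s := \lfloor L^{1/5} \rfloor$, $t := \lfloor L^{1/25} \rfloor$, and $b := \lfloor n/t \rfloor$. Then $t \le n^{1/10}$. By Corollary \ref{many}, it suffices to show that $h_V(b) \le Cd\exp(-cL^{1/25})$. Since $A_b$ permutes the weight spaces,
\begin{equation} \label{orbitsum}
h_V(b) \le \sum\nolimits_\mu \frac{\dim V_\mu}{|A_b \cdot \mu|}.
\end{equation}

Write weights in the usual $n' \in \{\ell, \ell+1\}$ coordinates, normalized to have sum zero in type $A$. Multiplicities are invariant under all permutations of the coordinates, and $A_b$ permutes the first $b$ coordinates in the natural way. Call $\mu$ \emph{sparse} if it is constant outside a set of $s$ coordinates. The coordinates of weights of $V$ lie in $\frac{1}{2n'}\Z \cap [-H,H]$, so there are at most $(n')^s(4n'H+1)^{s+1} \le \exp(CL^{3/10})$ sparse weights. By \eqref{smallmult}, they contribute at most $d\exp(-cL^{1/3})$ to \eqref{orbitsum}.

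Now consider an orbit of non-sparse weights under permutations of the coordinates. There is a set of values such that, for $\mu$ in this orbit, the set $Z$ of coordinates where $\mu$ takes one of these values has $s/2 \le |Z| \le n' - s/2$. Indeed, if some value occurs at least $s/2$ times, take it alone. If not, add values until $|Z|$ first reaches $s/2$, and note that $n' \ge 2s$.

For $\mu$ chosen uniformly in the orbit, $Z$ is a uniformly random set of its size. Thus $z := |Z \cap \{1, \ldots, b\}|$ and $b - z$ are hypergeometric variables, each with mean at least $u := sb/(2n')$. A hypergeometric variable with mean $u'$ is less than $u'/2$ with probability at most $\exp(-u'/8)$ \cite[Th.~2.10]{JLR}. When $z$ and $b-z$ are both at least $u/2$, we have $|A_b \cdot \mu| \ge \binom{b}{z} \ge 2^{u/2}$. So the non-sparse weights contribute at most $3d\exp(-u/8)$ to \eqref{orbitsum}. As $u \ge cs/t \ge cL^{4/25}$, the proof is complete.
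\end{proof}

\subsection*{Tensor products}

\begin{lem} \label{twists}
For $V = \bigotimes_{i \in I} L(\la_i)^{[i]}$ as at the start of this section, $\eps(G,V) \le 2\exp(-c|I|/\log(\ell+1))$.
\end{lem}

\begin{proof}
There are fewer than $a^2$ pairs of positive roots. So some combination of the fundamental coweights with coefficients in $\{1, \ldots, a^2\}$ takes distinct values on $\Phi^+$. Multiplying it by the index of connection, which is at most $\ell+1$, we get a cocharacter $\gamma$ as in Lemma \ref{levels}\eqref{half}. A difference $\nu$ of two weights of any one $L(\la_i)$ is a combination of simple roots with coefficients at most $pa^2$ in absolute value. Hence there is a positive integer $w \le C\log(\ell+1)$ such that
\[
|\qform{\sigma^j\nu, \gamma}| \le p^w/12 \quad \text{for all such $\nu$ and $0 \le j < \delta$.}
\]
Choose $I' \subseteq I \cap [0, f-w]$, with elements at distance at least $w$ from each other, such that $|I'| \ge |I|/w - 1$. We may assume that $I'$ is not empty. Put $V' := \bigotimes_{i \in I'} L(\la_i)^{[i]}$.

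Let $\nu = \sum_{i \in I'} p^i \nu_i$, where $\nu_i$ is a difference of two weights of $L(\la_i)$, and suppose that $\nu(g_\gamma) = 1$. We have $|\qform{\sigma^j\nu,\gamma}| \le q/6$ for $0 \le j < \delta$. Hence $|e(\nu)| \le q^\delta/3 < Q-1$, and \eqref{value} forces $e(\nu) = 0$. Reducing modulo $q$ gives $\qform{\nu,\gamma} = 0$. The spacing of $I'$ then gives $\qform{\nu_i,\gamma} = 0$ for every $i \in I'$.

Consequently each eigenspace of $g_\gamma$ on $V'$ lies in a tensor product of $\gamma$-levels, one from each factor. By Lemmas \ref{levels}\eqref{half} and \ref{easy}\eqref{tensor}, $\eps(g_\gamma, V) \le \eps(g_\gamma, V') \le 2^{-|I'|}$.
\end{proof}

\begin{prop} \label{defining}
Suppose $\car k = p$. If $V$ is an irreducible $kG$-module of dimension $d$, then $\eps(G,V) \le C\exp(-c(\log d)^{1/50})$.
\end{prop}

\begin{proof}
Assume that $L := \log d$ is large, and write $V = \bigotimes_{i \in I} L(\la_i)^{[i]}$. By Corollary \ref{rank}, we may assume that $\log(\ell+1) \le L^{1/4}$. If $|I| \ge \sqrt{L}$, apply Lemma \ref{twists}. Otherwise some factor has $\log \dim L(\la_i) \ge \sqrt{L}$. Twisting does not change the dimensions of eigenspaces, so the claim follows from Proposition \ref{restricted} and Lemma \ref{easy}\eqref{tensor}.
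\end{proof}

\section{Proof of Theorem \ref{MT} and its corollaries} \label{proof.sec}

\begin{proof}[Proof of Theorem \ref{MT}]
By enlarging $C$ we may discard the trivial module and any finite list of groups. By the classification of the finite simple groups and their Schur multipliers \cite[\S6.1]{GLS}, we may therefore assume that $G$ is a quotient of $\At_n$ or of a group $\bG^F$ as in \S\ref{classical.sec}. Propositions \ref{alt}, \ref{cross} and \ref{defining} give $\eps(G,V) \le C\exp(-c(\log d)^{1/50})$ in all cases, which implies the stated bound.
\end{proof}

Corollary \ref{GMconj} follows by extending scalars to an algebraic closure.

\begin{proof}[Proof of Corollary \ref{weights}]
We may assume that the group $\bG$ is simply connected. We may also assume that the characteristic is positive, because the character of $L(\la)$ in characteristic zero agrees with its character in all sufficiently large characteristics. For a sufficiently large power $q$ of the characteristic, $\bG(\F_q)$ is quasisimple and irreducible on $L(\la)$. So the set of $g \in \bG$ satisfying the bound of Theorem \ref{MT} is nonempty. It is open, hence contains a semisimple element, which we may conjugate into $T$. Each weight space lies in an eigenspace of that element.
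\end{proof}

We have not tried to optimize the exponent $1/60$. In view of Example \ref{sharp} and Proposition \ref{cross}, one may ask: \emph{Is $\eps(G,V) \le C\exp(-c\sqrt{\log d})$ for all finite quasisimple $G$ and all irreducible $V$?}

\end{document}
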